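\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\kcut}{\textsc{$k$-Cut}\xspace}

\title{Tree Packing and Minimum Weight Cliques for Minimum $k$-cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Chekuri, Quanrud and Xu used a tree packing to find a minimum
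  $k$-cut in $\tilde{O}(mn^{2k-3})$ time. Later work lowered the
  exponent of $n$ to $k-1$ for capacitated graphs and to about $6k/7$
  for simple graphs. The problem is known to be at least as hard as
  finding a minimum weight clique on $k-1$ nodes.

  We prove the converse. For every fixed $k \ge 3$, minimum $k$-cut
  reduces deterministically, in $n^{2+o(1)}$ time, to one instance of
  minimum weight $(k-1)$-clique on $n^{1+o(1)}$ nodes. The two problems
  therefore have the same exponent. With the recent subcubic algorithm
  for the min-plus product this gives a running time of
  $n^{k-1-\floor{(k-1)/3}/2000+o(1)}$ for polynomially bounded
  capacities. For simple graphs we match the matrix multiplication
  bound for detecting a $(k-1)$-clique, which is
  $n^{\omega(k-1)/3+o(1)}$ when $3$ divides $k-1$. Both results come
  from a small family of spanning trees, in one of which the edges of
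  an optimum cut can be specified by $k-1$ choices from lists of
  almost linear size.
\end{abstract}

\section{Introduction}
\label{sec:intro}
The input to the \kcut problem is an undirected graph $G=(V,E)$ with
$n$ vertices, $m$ edges and non-negative edge capacities $c$. The task
is to split $V$ into $k$ non-empty parts so that the edges between
different parts have the least possible capacity, which we denote by
$\lambda_k$. The case $k=2$ is the global minimum cut problem and can
be solved in near-linear time \cite{Karger00,HLRW24}. Goldschmidt and
Hochbaum \cite{GH94} gave a polynomial-time algorithm for each fixed
$k$, and Karger and Stein \cite{KS96} a randomized one with running
time $\tilde{O}(n^{2k-2})$. Thorup \cite{Thorup08} packed spanning
trees so that one of them has at most $2k-2$ edges in a given minimum
$k$-cut. Chekuri, Quanrud and Xu \cite{CQX} obtained the bound $2k-3$
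from the dual of an LP relaxation, and with it a deterministic
algorithm that takes $\tilde{O}(mn^{2k-3})$ time once the LP is solved.

The exponent has since been halved. Gupta, Lee and Li \cite{GLL18}
applied matrix multiplication to the choice of tree edges and obtained
$n^{(2\omega/3+o(1))k}$ time for small integer capacities, where
$\omega$ is the exponent of matrix multiplication. Gupta, Harris, Lee
and Li \cite{GHLL22} showed that random contraction lists all minimum
$k$-cuts in $\tilde{O}(n^k)$ time. This is optimal for listing, since a
cycle has $\binom{n}{k}$ of them, and Cong and Xu \cite{CX26} have
determined the exponent for the number of approximate $k$-cuts as well.
A single optimum can be found faster. Li and Vaughn \cite{LV26} gave a
randomized $\tilde{O}(n^{k-2}(m+n))$-time algorithm, and Vaughn
\cite{Vaughn26} a deterministic $\tilde{O}(n^{k-1})$-time algorithm for
polynomially bounded capacities. The latter is the best bound we know
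of for capacitated graphs. For \emph{simple} unweighted graphs He and
Li \cite{HL22} brought the coefficient of $k$ in the exponent below
one, and the randomized algorithm in \cite{LV26} has exponent about
$6k/7$.

Lower bounds for \kcut come from cliques. Minimum weight $(k-1)$-clique
reduces to \kcut, and $(k-1)$-clique detection reduces to \kcut in
simple graphs \cite{DEFPR03,GLL18,Li19}. For this reason $n^{k-1}$ was
thought to be optimal for capacitated graphs, until Alman and
Vassilevska Williams \cite{AV26} found a truly subcubic algorithm for
the min-plus product and hence faster algorithms for weighted cliques.
As noted in \cite{Vaughn26}, this removes the lower bound. It does not
supply a faster algorithm for \kcut, because the reduction goes in the
wrong direction.

\paragraph{Motivation and contributions:} We ask whether cliques are
the only source of difficulty in \kcut, and show that they are. The
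best choice of $t$ edges to delete from a given tree is a weighted
clique problem on $t$ nodes. The packing of \cite{CQX} has $t=2k-3$,
which is about twice what the lower bound calls for. Our results remove
this loss. Throughout, $k \ge 3$ is fixed.

\begin{itemize}
\item We construct $n^{o(1)}$ spanning trees, each with a list of
  $O(n)$ small edge sets that we call bundles. For every minimum
  $k$-cut, one of the trees crosses it $O(1)$ times, and the crossing
  edges lie in $k$ bundles together with a known set of constant size
  (Theorem~\ref{thm:frames} and Lemma~\ref{lem:skeleton}).

\item We reduce \kcut, deterministically and in $n^{2+o(1)}$ time, to
  minimum weight $(k-1)$-clique on $n^{1+o(1)}$ nodes
  (Theorem~\ref{thm:main}). With randomization the overhead is
  polylogarithmic. Thus the two problems have the same exponent for
  every $k \ge 3$. For polynomially bounded capacities we obtain the
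  running time $n^{k-1-\floor{(k-1)/3}/2000+o(1)}$, a polynomial
  improvement on \cite{Vaughn26} for every $k \ge 4$. For integer
  capacities at most $U$ we obtain $Un^{\omega k/3+O(1)}$
  (Corollary~\ref{cor:times}).

\item For simple graphs and $k \ge 4$ we give a deterministic algorithm
  whose exponent is that of the matrix multiplication algorithm for
  $(k-1)$-clique detection (Theorem~\ref{thm:simple}). The coefficient
  of $k$ drops from $6/7$ to $\omega/3$, which is below $0.791$
  \cite{ADVXXZ25}. In particular, $4$-cut in simple graphs takes
  $n^{\omega+o(1)}$ time and is equivalent to triangle detection.
\end{itemize}

The main new ingredient is Theorem~\ref{thm:frames}. Its proof uses the
linear bound of \cite{GHLL22} on the number of cuts of capacity below
$2\lambda_k/k$. To pass from $k$ choices to $k-1$ we use an idea of Li
and Vaughn \cite{LV26}: after a perturbation, some part of an optimum
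solution is one of these cuts. For simple graphs we also use the
decomposition of a cut into a border and islands due to He and Li
\cite{HL22}.

\paragraph{Organization:} Section~\ref{sec:prelim} collects notation
and the results we quote. Section~\ref{sec:packing} constructs the
trees in an unweighted multigraph with a small minimum $k$-cut, and
Section~\ref{sec:skeleton} approximates a capacitated graph by such a
multigraph. Section~\ref{sec:clique} contains the reduction to cliques.
Simple graphs are treated in Section~\ref{sec:simple}.

\section{Preliminaries}
\label{sec:prelim}
We assume that $n \ge k$ and that $G$ is given by its matrix of
non-negative integer capacities. Arithmetic on numbers with
$O(\log (nU))$ bits takes unit time, where $U$ is the largest capacity.
All hidden constants, including exponents of $\log n$, may depend on
$k$. We fix
$$\eps = \frac{1}{20k^2}.$$
A \emph{$j$-cut} is a partition of $V$ into exactly $j$ non-empty
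parts, and a \emph{cut} is a $2$-cut. We write $c(\cP)$ for the
capacity of the edges that cross a partition $\cP$, and $\delta(S)$ for
the set of edges leaving $S$. In an unweighted multigraph $H$ the
corresponding edge sets are $E_H(\cP)$ and $\delta_H(S)$. Edges keep
their identity under contraction, and a tree is identified with its
edge set.

\begin{theorem}[Tutte and Nash-Williams \cite{Tutte61,NW61}]
  \label{thm:tnw}
  A $2p$-edge-connected multigraph has $p$ edge-disjoint spanning trees.
\end{theorem}

The trees can be found in $O(m \log m + p^2n^2)$ time \cite{RT85}.

\begin{theorem}[\cite{GHLL22}]
  \label{thm:ghll}
  A graph on $n \ge k$ vertices has fewer than $2^{k-2}$ cuts of
  capacity less than $\lambda_k/(k-1)$, and at most $C_1n$ cuts of
  capacity less than $2\lambda_k/k$, where $C_1$ depends only on $k$.
\end{theorem}

We take $C_1 \ge 2^k$, so that $C_1 n$ also bounds the total number of
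cuts when $n<k$.

A \emph{tree cut sparsifier} of quality $\beta$ is a capacitated tree
on a superset of $V$ with the following property. For every
$S \subseteq V$, the cheapest set of tree edges that separates $S$ from
$V \setminus S$ has capacity between $c(\delta(S))$ and
$\beta\, c(\delta(S))$.

\begin{theorem}
  \label{thm:sparsifier}
  Let $G$ be connected with polynomially bounded integer capacities. A
  tree cut sparsifier of quality $n^{o(1)}$ can be computed
  deterministically in $m^{1+o(1)}$ time \cite{BCK24}. One of quality
  $\log^{O(1)} n$ can be computed with high probability in
  $\tilde{O}(m)$ time \cite{RST14,Peng16}.
\end{theorem}

This is the only step at which we may use randomness. We write
$\Oh(\cdot)$ to hide a factor $n^{o(1)}$ when the first construction is
used and a factor $\log^{O(1)} n$ when the second is used. In both
cases $(\beta\log n)^{O(1)} = \Oh(1)$.

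\paragraph{Orders and breaks:} Suppose the vertices are numbered
$1,\ldots,n$. The \emph{gap} $i$ is the position between $i$ and $i+1$.
It is a \emph{break} of $\cP$ if these two vertices lie in different
parts. After computing prefix sums of the capacity matrix in $O(n^2)$
time, we can find the capacity between any two intervals in constant
time. Given a spanning tree $T$, we root it and number the vertices in
preorder. The vertices below an edge $f \in T$ then form an interval,
and we call the at most two gaps at its ends the \emph{gaps of $f$}.
Every break $i$ of $\cP$ is a gap of a tree edge that crosses $\cP$,
because the tree path from $i$ to $i+1$ contains such an edge.

\paragraph{Clique instances:} An \emph{$r$-instance} is an $r$-partite
graph with integer weights on its nodes and edges. A \emph{clique} of
the instance consists of $r$ pairwise adjacent nodes, one from each
class. Its weight is the total weight of its nodes and edges. The
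cliques of a disjoint union of $r$-instances are those of the
individual instances. For $r \ge 2$ the node weights can be removed:
add the weight of each node to all of its edges into the cyclically
next class.

For $r \ge 3$ write $r=r_1+r_2+r_3$ with the three terms as equal as
possible, and let $\omega_r$ be the exponent for multiplying an
$n^{r_1} \times n^{r_2}$ matrix by an $n^{r_2} \times n^{r_3}$ matrix.
Then $\omega_r \le \omega\floor{r/3} + (r \bmod 3)$. Dividing the
classes into three groups, and taking the cliques within each group as
new nodes, turns cliques into triangles. This is how $r$-cliques are
detected in $n^{\omega_r+o(1)}$ time \cite{NP85,EG04}.

\section{Tree packing and light cuts}
\label{sec:packing}
Let $\mu$ be a positive multiple of $4$. We call a connected unweighted
multigraph $H$ \emph{rich} if each of its $k$-cuts has at least
$(1+\eps)k\mu$ edges. This property is preserved when vertices are
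identified. In our application a minimum $k$-cut has about $k\mu$
edges. If $H$ had $\mu$ disjoint spanning trees then one of them would
cross that cut at most $k$ times. By Theorem~\ref{thm:tnw} the only
obstacles are the cuts with fewer than $2\mu$ edges, which we call
\emph{light}. By Theorem~\ref{thm:ghll} a rich multigraph has at most
$C_1|V(H)|$ light cuts.

We will destroy each light cut by contracting one of its edges. Let $J$
be the unknown edge set of the optimum $k$-cut. Sometimes we cannot
avoid contracting an edge of $J$, and we want to charge such a
contraction to $\mu$ edges of $J$. For this purpose each light cut
receives a subset of $\mu$ edges, its \emph{witness}, in such a way
that the witnesses overlap little.

\subsection{Witnesses for light cuts}

\begin{lemma}
  \label{lem:deficient}
  There is a constant $C_2$ such that the following holds for every
  rich $H$ and every $X \subseteq E(H)$. At most $C_2(1+|X|/\mu)$ light
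  cuts of $H$ have fewer than $\mu$ edges outside $X$.
\end{lemma}
\begin{proof}
  Take a Gomory-Hu tree \cite{GomoryHu61} of $H-X$ and contract its
  edges of weight at least $\mu$. Let $\Gamma$ be the resulting tree
  and $p$ its number of nodes. Each node of $\Gamma$ is a set of
  vertices that are pairwise $\mu$-edge-connected in $H-X$, and each
  edge of $\Gamma$ defines a cut with fewer than $\mu$ edges in $H-X$.
  A cut counted by the lemma splits no node of $\Gamma$. It is
  therefore a light cut of the rich multigraph obtained from $H$ by
  shrinking every node to a vertex, and there are at most $C_1p$ such
  cuts. It remains to bound $p$, and we may assume $p \ge k$.

  Call a node \emph{dirty} if more than $\eps\mu$ edges of $X$ have an
  end in it, and \emph{clean} otherwise. The number $d$ of dirty nodes
  is at most $2|X|/(\eps\mu)$. Suppose that some $k-1$ clean nodes are
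  together incident to at most $k$ edges of $\Gamma$. Consider the
  $k$-cut whose parts are these nodes and the rest of the graph. An
  edge of $H-X$ that leaves a node belongs to the cut defined by one of
  the edges of $\Gamma$ at that node. So this $k$-cut has fewer than
  $k\mu+(k-1)\eps\mu$ edges, which contradicts richness.

  It follows that $\Gamma$ has at most $k-2$ clean leaves, and no path
  of $k-1$ clean nodes of degree two. Call a node \emph{special} if it
  is dirty or its degree is not two. A tree has fewer nodes of degree
  at least three than it has leaves, so at most $2(d+k)$ nodes are
  special. The other nodes form fewer than $2(d+k)$ paths, each with at
  most $k-2$ nodes. Hence $p \le 2(k-1)(d+k)$, and $C_2 = 4kC_1/\eps$
  suffices.
\end{proof}

\begin{lemma}
  \label{lem:witness}
  Let $H$ be rich, and consider a family of distinct light cuts of $H$.
  To all but at most $2C_2$ of them we can assign a witness, consisting
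  of exactly $\mu$ edges of the cut, so that each edge lies in at most
  $4C_2$ witnesses.
\end{lemma}
\begin{proof}
  We remove cuts from the family one at a time. Suppose $N>2C_2$ cuts
  remain. Let $X$ be the set of edges that lie in more than $4C_2$ of
  them, so that $|X| \le 2\mu N/(4C_2)$. By Lemma~\ref{lem:deficient},
  at most $C_2+N/2<N$ of the remaining cuts have fewer than $\mu$ edges
  outside $X$. Choose a remaining cut with at least $\mu$ edges outside
  $X$, let $\mu$ of these edges be its witness, and remove the cut.
  When an edge is first placed in a witness it lies in at most $4C_2$
  remaining cuts, so it is used at most $4C_2$ times.
\end{proof}

A \emph{selection} chooses one edge from each witness. It is
\emph{safe} for an edge set $J$ if it chooses an edge of $J$ only from
witnesses that are contained in $J$. We find a safe selection without
knowing $J$ by hashing modulo small primes, as in \cite{FKS84}.

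\begin{lemma}
  \label{lem:selection}
  Suppose there are $N = O(n)$ witnesses, as in
  Lemma~\ref{lem:witness}. We can list $(\mu\log n)^{O(1)}$ selections
  so that for every $J$ with $|J| \le 2k\mu$, one of them is safe for
  $J$.
\end{lemma}
\begin{proof}
  Number the witnesses from $1$ to $N$, and number the edges of each
  witness from $1$ to $\mu$. Put $D=8kC_2$. Since
  $\sum_W |W \cap J| \le D\mu$, at most $D\mu$ witnesses meet $J$. By
  averaging, there is also an index $i$ such that at most $D$ witnesses
  have their $i$th edge in $J$. The product of the pairwise differences
  of the numbers of the witnesses that meet $J$ is at most
  $N^{(D\mu)^2}$. Hence these numbers are distinct modulo some prime
  $\pi$ among the first $\floor{(D\mu)^2\log_2 N}+1$ primes.

  We list one selection for every choice of such a prime $\pi$, a
  default index $i$, and at most $D$ residues modulo $\pi$, each with
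  an index of its own. A witness uses the index attached to the residue
  of its number if there is one, and the default index otherwise. To
  obtain a safe selection, take $\pi$ and $i$ as above. For each
  witness $W \not\subseteq J$ whose $i$th edge is in $J$, attach to its
  residue the index of an edge of $W \setminus J$. This changes the
  choice of no other witness that meets $J$.
\end{proof}

\subsection{Trees and bundles}

A \emph{frame} of $H$ consists of a spanning tree $T$, a set $Z$ of
$O(1)$ edges, and a list $\cW$ of $O(|V(H)|)$ sets of $\mu$ edges each,
such that every edge lies in $O(1)$ members of $\cW$. For an edge set
$Y$ let
$$\cl(Y) = Y \cup \bigcup \{W \in \cW : W \cap Y \neq \emptyset\}.$$
Note that $|\cl(Y)| = O(\mu|Y|)$. The \emph{bundles} of the frame are
the sets $\cl(W)$ for $W \in \cW$, the sets $\{f\}$ for $f \in T$, and
the empty set. Thus a frame has $O(|V(H)|)$ bundles, each with
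$O(\mu^2)$ edges.

\begin{theorem}
  \label{thm:frames}
  Let $H$ be a rich multigraph with at most $n$ vertices and $O(\mu n)$
  edges. In $n^2(\mu\log n)^{O(1)}$ deterministic time we can compute
  $(\mu\log n)^{O(1)}$ frames with the following property. For all edge
  sets $Y \subseteq J \subseteq E(H)$ with $|J| \le 2k\mu$, one of the
  frames has bundles $B_1,\ldots,B_t$ such that
  $$T \cap J \subseteq Z \cup \cl(Y) \cup B_1 \cup \cdots \cup B_t,
  \qquad t \le \frac{|J \setminus Y|}{\mu}+\eps, \qquad
  |T \cap J| \le h.$$
  Here $h$ is a constant that depends only on $k$.
\end{theorem}
\begin{proof}
  We raise the connectivity of $H$ by contractions, first to $\mu$,
  then to $3\mu/2$, and then to $2\mu$. The intermediate value serves
  only to make the enumeration of cuts fast.

  While the current graph has a cut with fewer than $\mu$ edges, we add
  an edge of that cut to $Z$ and contract it. This happens at most
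  $k-2$ times. Indeed, each of these cuts separates the ends of its
  contracted edge and no later cut does. The common refinement of $k-1$
  of them would thus have at least $k$ parts and fewer than $(k-1)\mu$
  crossing edges.

  Next we perform the following round for $\theta=3\mu/2$ and then for
  $\theta=2\mu$. List the cuts of the current graph that have fewer
  than $\theta$ edges, apply Lemma~\ref{lem:witness} to them, and add
  the witnesses to $\cW$. Add to $Z$ one edge of each cut that received
  no witness. Then branch over the selections of
  Lemma~\ref{lem:selection}, and in each branch contract the selected
  edges and the new edges of $Z$. Every listed cut has had an edge
  contracted, so the graph is now $\theta$-edge-connected or a single
  vertex.

  After the second round we take $\mu$ disjoint spanning trees of the
  current graph, which are empty if it is a single vertex. Each such
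  tree $T'$, together with a maximal forest of the contracted edges,
  forms a spanning tree $T$ of $H$. We output the frame $(T,Z,\cW)$. We
  have $|Z| \le k+4C_2$, and every edge lies in at most $8C_2$ members
  of $\cW$.

  Now fix $Y \subseteq J$, and follow a branch in which both selections
  are safe for $J$. Let $W_1,\ldots,W_s$ be a maximal collection of
  pairwise disjoint members of $\cW$ contained in $J \setminus Y$. A
  selected edge that lies in $J$ comes from a witness $W \subseteq J$.
  By maximality $W$ meets $Y$ or some $W_i$, so the edge lies in
  $\cl(Y)$ or in some $\cl(W_i)$. Put
  $J' = J \setminus (Y \cup W_1 \cup \cdots \cup W_s)$, so that
  $|J'| = |J \setminus Y|-s\mu$. By averaging over the $\mu$ disjoint
  trees, one of them satisfies
  \begin{equation}
    \label{eq:average}
    |T' \cap J'| + \frac{\eps}{2k}\,|T' \cap J|
    \le \frac{|J'|}{\mu}+\eps
    = \frac{|J \setminus Y|}{\mu}-s+\eps.
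  \end{equation}
  We take the bundles $\cl(W_1),\ldots,\cl(W_s)$ and $\{f\}$ for
  $f \in T' \cap J'$. With $Z \cup \cl(Y)$ they cover $T \cap J$, and
  (\ref{eq:average}) bounds their number as claimed. It also shows that
  $|T' \cap J| \le 2k(2k+\eps)/\eps$. At most
  $8C_2|J|/\mu \le 16kC_2$ witnesses are contained in $J$, so at most
  this many selected edges lie in $J$. Hence $|T \cap J|$ is bounded by
  a constant $h$.

  It remains to bound the time. The first step takes at most $k-1$
  minimum cut computations. At the start of the two rounds the graph
  has $\mu/2$ and $3\mu/4$ disjoint spanning trees respectively, which
  in both cases is at least $\theta/3$. As in \cite{Karger00}, each cut
  to be listed therefore crosses one of these trees at most twice. We
  evaluate all cuts that cross a given tree at most twice in $O(n^2)$
  time by prefix sums. Only $O(n)$ of them are light, so we can write
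  these out and remove duplicates. The procedure of
  Lemma~\ref{lem:witness} has $O(n)$ steps, each taking $O(\mu n)$
  time.
\end{proof}

\section{A skeleton for \kcut}
\label{sec:skeleton}
To use Theorem~\ref{thm:frames} we need a rich multigraph with
$\mu=\Oh(1)$ that approximates $G$. It will only be used to produce
trees and bundles, so it need not be a subgraph of $G$. We follow the
plan of Li \cite{Li21} for $k=2$. Cuts that have a short description in
a hierarchical decomposition are preserved by derandomized rounding,
and a crude extra graph keeps all other cuts large.

In this section we assume $\lambda_k>0$, and that we know a number
$\Lambda$ with
\begin{equation}
  \label{eq:estimate}
  \Lambda \le \lambda_k \le (1+\eps/5)\Lambda.
\end{equation}
Call a partition $\cP$ of $V$ \emph{relevant} if it has at most $k$
parts and $c(\cP) \le \lambda_k$.

\begin{lemma}
  \label{lem:laminar}
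  In $\Oh(n^2)$ time we can compute a laminar family $\cL$ of subsets
  of $V$ and an integer $q=\Oh(1)$ with the following properties.
  \begin{enumerate}
  \item For each relevant $\cP$ there are at most $q$ members of $\cL$
    such that any two vertices in different parts of $\cP$ are
    separated by one of them.
  \item Each $A \in \cL$ satisfies
    $\sum_{e \in \delta(A)} \min\{c_e,\Lambda\} = \Oh(\Lambda)$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Give each pair $e$ of vertices the capacity
  $c'_e = 1+\floor{n^2\min\{c_e,\Lambda\}/\Lambda}$. Every $k$-cut has
  $c'$-capacity at least $n^2$, and every part $S$ of a relevant
  partition has $c'(\delta(S)) \le 3n^2$. Compute a tree cut sparsifier
  for $c'$, of quality $\beta$, and root it. For a tree edge $f$ let
  $A_f$ be the set of vertices of $V$ below $f$. Then $c'(\delta(A_f))$
  is at most the capacity of $f$. Let $\cL$ consist of the sets
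  $A_f \neq \emptyset,V$ for which $f$ has capacity at most
  $3\beta n^2$. The second property follows.

  A part $S$ of a relevant partition is separated from $V \setminus S$
  by tree edges of total capacity at most $3\beta n^2$. At most
  $3\beta k$ of these edges have capacity at least $n^2/(k-1)$. By
  Theorem~\ref{thm:ghll} applied to $c'$, the others define fewer than
  $2^{k-2}$ distinct cuts of $V$. Taking one set for each distinct cut,
  over all parts $S$, proves the first property with
  $q = k(\lceil 3\beta k\rceil+2^k)$.
\end{proof}

\begin{lemma}
  \label{lem:skeleton}
  In $\Oh(n^2)$ time we can compute a multiple $\mu=\Oh(1)$ of $4$ and
  a rich multigraph $H$ on $V$ with $O(\mu n)$ edges such that every
  relevant partition $\cP$ satisfies
  \begin{equation}
    \label{eq:skeleton}
    \left|\frac{|E_H(\cP)|}{\mu}-\frac{k\,c(\cP)}{\lambda_k}\right|
    \le 5k\eps.
  \end{equation}
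\end{lemma}
\begin{proof}
  Number the vertices so that each member of $\cL$ is an interval. Then
  a relevant partition has at most $2q$ breaks. Put $\eta=\eps/5$ and
  $L=(1+3\eps)k\mu$, where $\mu=\Theta(q^2\log^3 n)$ with a
  sufficiently large constant. For $u<v$ let $x_{uv}=Lc_{uv}/\Lambda$.

  A \emph{box} is the set of pairs $u<v$ in a product of two dyadic
  intervals. There are $O(n^2)$ boxes, and each pair lies in
  $O(\log^2 n)$ of them. We round $x$ to a non-negative integer vector
  $y$ so that
  \begin{equation}
    \label{eq:box}
    |y(Q)-x(Q)| \le \eta\, x(Q)+O(\log n) \quad\text{for every box } Q.
  \end{equation}
  This is a standard use of pessimistic estimators \cite{Raghavan88}.
  Setting the integer parts aside, we may assume that $x_{uv}<1$ for
  all pairs. We process the pairs in turn and maintain
  $$\Phi=\sum_Q \left((1+\eta)^{y(Q)}e^{-\eta x(Q)}
    +(1-\eta)^{y(Q)}e^{\eta x(Q)}\right),$$
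  where only processed pairs are counted in $x(Q)$ and $y(Q)$. Setting
  $y_{uv}=1$ with probability $x_{uv}$, and $y_{uv}=0$ otherwise, does
  not increase $\Phi$ in expectation. So one of the two values does not
  increase $\Phi$, and we choose it. At the end $\Phi=O(n^2)$, and
  taking the logarithm of each term gives (\ref{eq:box}). Each step
  changes $O(\log^2 n)$ terms, and inverse polynomial relative
  precision suffices.

  Let $H_0$ have $y_{uv}$ copies of each pair $uv$, and
  $\floor{\eta L/(2q)} \ge \eta L/(4q)$ further copies of each pair of
  consecutive vertices. Then $H_0$ is connected, and a partition with
  at least $4q/\eta$ breaks is crossed by at least $L$ edges. If $\cP$
  has fewer breaks than that, the set of pairs that cross it is a
  disjoint union of $O(q^2\log^2 n)$ boxes. By (\ref{eq:box}) and the
  choice of $\mu$ we then have
  $|y(\cP)-x(\cP)| \le \eta\, x(\cP)+\eta L$.

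  A $k$-cut has $x(\cP) \ge L$. In either case it therefore has at
  least $(1-2\eta)L \ge (1+\eps)k\mu$ edges in $H_0$. Now let $\cP$ be
  relevant. By (\ref{eq:estimate}), $x(\cP)$ is within $\eta L$ of
  $Lc(\cP)/\lambda_k$. The rounding error is at most $3\eta L$, and the
  further copies contribute at most $\eta L$. So $|E_{H_0}(\cP)|$ is
  within $\eps L$ of $Lc(\cP)/\lambda_k$. Dividing by $\mu$ gives
  (\ref{eq:skeleton}) for $H_0$.

  Finally, as in \cite{NI92}, we remove $\lceil 2L\rceil$ maximal
  forests from $H_0$ one after another and let $H$ be their union. If
  an edge of $E_{H_0}(\cP)$ is missing from $H$ then each of the
  forests crosses $\cP$. So every partition retains all of its crossing
  edges or at least $2L$ of them, and both conclusions hold for $H$.
\end{proof}

\paragraph{Guessing $\Lambda$:} Let $\sigma$ be the $(k-1)$st smallest
capacity in a maximum spanning tree, where absent edges have capacity
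zero. Every $k$-cut contains $k-1$ edges of this tree, so
$\lambda_k \ge \sigma$. Deleting the $k-1$ smallest tree edges defines
a $k$-cut in which every edge has capacity at most $\sigma$, so
$\lambda_k \le n^2\sigma$. Hence one of $O(\log n)$ known values
satisfies (\ref{eq:estimate}). We try all of them, and abandon a run
that cannot proceed or exceeds its bounds on time and size. A wrong
value does no harm, because every clique that we construct below
represents an actual $k$-cut at its actual capacity, whatever $H$ is.
For the same reason we can repeat the randomized version $O(\log n)$
times to reduce its failure probability.

\section{From \kcut to minimum weight cliques}
\label{sec:clique}
In this section we prove the main result.

\begin{theorem}
  \label{thm:main}
  Fix $k \ge 3$. There is a deterministic algorithm that, given a
  capacitated graph $G$ on $n$ vertices, runs in $n^{2+o(1)}$ time and
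  outputs a graph with $n^{1+o(1)}$ nodes and non-negative integer edge
  weights of magnitude $O(c(E))$ in which the minimum weight of a
  $(k-1)$-clique is $\lambda_k$. Any such clique of minimum weight
  yields a minimum $k$-cut of $G$ in $O(n)$ time. A randomized version
  runs in $\tilde{O}(n^2)$ time, outputs $\tilde{O}(n)$ nodes, and is
  correct with high probability.
\end{theorem}

\subsection{Encoding partitions as cliques}

We describe a partition by a labelling of $V$ with labels from
$\{1,\ldots,k\}$. The next lemma makes each node of a clique
responsible for labelling a portion of the vertices.

\begin{lemma}
  \label{lem:encode}
  Suppose we are given an order of $V$, a number $k' \le k$, and
  non-empty families $\cF_1,\ldots,\cF_r$ with $1 \le r \le k$. Each
  family consists of $\Oh(n)$ sets of $\Oh(1)$ gaps. In $\Oh(n^2)$ time
  we can build $\Oh(1)$ $r$-instances, with $\Oh(|\cF_j|)$ nodes in
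  class $j$ and weights between $0$ and $c(E)$, such that the following
  hold.
  \begin{enumerate}
  \item Each node has a \emph{territory} consisting of $O(1)$ labelled
    intervals. The territories of the nodes of any clique partition
    $V$, and their labels define a $k'$-cut whose capacity is the
    weight of the clique.
  \item A $k'$-cut arises from a clique whenever it has at most $2h$
    breaks and these lie in $F_1 \cup \cdots \cup F_r$ for some
    $F_j \in \cF_j$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  If $k'=1$ we use a single clique of weight zero and give all of $V$
  to its first node. Assume $k' \ge 2$. A \emph{pattern} consists of a
  number $p \le 2h$ of breaks, labels $\psi_0,\ldots,\psi_p$ among
  which exactly $k'$ distinct values occur, a class that \emph{owns}
  each of the $p$ breaks, and integers $\ell_1,\ldots,\ell_{p-1}$
  between $0$ and $\log_2 n$. There are $\Oh(1)$ patterns. Gaps
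  $b_1,\ldots,b_p$ \emph{fit} the pattern if
  \begin{equation}
    \label{eq:fit}
    2^{\ell_i}\left(\floor{b_i/2^{\ell_i}}+1\right)
    =2^{\ell_i}\floor{b_{i+1}/2^{\ell_i}}
    \qquad\text{for } 1 \le i<p.
  \end{equation}
  Let $m_i$ be the common value of the two sides, and put $m_0=0$ and
  $m_p=n$. Then $b_i<m_i \le b_{i+1}$ for $1 \le i<p$, so the gaps are
  increasing. Conversely, every increasing sequence satisfies
  (\ref{eq:fit}) when $\ell_i$ is the highest binary position in which
  $b_i$ and $b_{i+1}$ differ.

  Assign to break $i$ the interval $(m_{i-1},b_i]$ with label
  $\psi_{i-1}$, and the interval $(b_i,m_i]$ with label $\psi_i$. By
  (\ref{eq:fit}) both intervals can be computed from the pattern and
  $b_i$ alone. For gaps that fit the pattern these intervals partition
  $V$, and every label of the pattern is used.

  We build one instance for each pattern. A node of class $j$ is a
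  choice of values for the breaks owned by $j$, all taken from one
  member of $\cF_j$. Its territory consists of the intervals of these
  breaks. A class that owns no break has one node, with empty
  territory. We keep a node, or join two nodes of different classes, if
  their intervals are disjoint subsets of $V$ and they satisfy each
  equation in (\ref{eq:fit}) that involves only their breaks. An
  equation involves at most two classes, so the cliques are exactly the
  choices that fit the pattern.

  The weight of a node is the capacity of the edges inside its
  territory whose ends have different labels. The weight of an edge of
  the instance is defined in the same way from the edges between the
  two territories. In a clique, every edge of the $k'$-cut is counted
  exactly once. Each weight is found in constant time from prefix sums.
\end{proof}

\subsection{The reduction}

Theorem~\ref{thm:frames} with $Y=\emptyset$, together with
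Lemmas~\ref{lem:skeleton} and~\ref{lem:encode}, already reduces \kcut
to cliques on $k$ nodes. To save one node we let the first class choose
an entire part of the optimum. This requires a short list of
candidates, which we obtain by keeping the cheapest cuts of each tree,
as in \cite{LV26}.

\begin{lemma}
  \label{lem:list}
  Assume (\ref{eq:estimate}). In $\Oh(n^2)$ time we can compute a list
  $\cS$ of $\Oh(n)$ distinct cuts that includes every cut of capacity
  less than $2\lambda_k/k$.
\end{lemma}
\begin{proof}
  Compute the skeleton $H$ of Lemma~\ref{lem:skeleton} and its frames.
  If $c(\delta(S))<2\lambda_k/k$ then
  $|\delta_H(S)| \le (2+5k\eps)\mu$. Apply Theorem~\ref{thm:frames}
  with $J=\delta_H(S)$ and $Y=\emptyset$. In some frame $T \cap J$ has
  at most $h$ edges and lies in the union of $Z$ and two bundles.

  In each frame there are $\Oh(n^2)$ non-empty sets of tree edges of
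  this form. Each is the set of crossing tree edges of a unique cut.
  The sides of that cut consist of $O(1)$ intervals, so its capacity
  can be found in constant time. We keep the $C_1n$ cheapest distinct
  cuts of each frame. By Theorem~\ref{thm:ghll}, no cut of capacity
  less than $2\lambda_k/k$ is discarded. Finally we write out the
  retained cuts and remove duplicates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  By induction on $k$ we construct, in $\Oh(n^2)$ time, a
  $(k-1)$-instance with $\Oh(n)$ nodes and weights between $0$ and
  $c(E)$. Every clique will represent a $k$-cut whose capacity is the
  weight of the clique, and some clique will represent a minimum
  $k$-cut. Removing the node weights then gives the theorem. The
  induction starts at $k=2$, where we compute a minimum cut
  \cite{HLRW24} and use a single node.

  Let $k \ge 3$. Fix a vertex $v_0$. Define $\tilde{c}$ by multiplying
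  all capacities by $n$ and then adding $1$ to every pair that contains
  $v_0$. Let $\cP$ be a minimum $k$-cut for $\tilde{c}$, and let
  $\tilde{\lambda}>0$ be its value. Only $n-1$ units were added, so
  $\cP$ is also a minimum $k$-cut for $c$. Let $S_0$ be the part that
  contains $v_0$ and let $S_1$ be another part. Modulo $n$ we have
  $\tilde{c}(\delta(S_0)) \equiv n-|S_0|$ and
  $\tilde{c}(\delta(S_1)) \equiv |S_1|$. These residues differ, because
  $k \ge 3$ implies $0<|S_1|<n-|S_0|<n$. The $k$ boundaries have
  average capacity $2\tilde{\lambda}/k$ and are not all equal. So some
  part $S$ of $\cP$ satisfies
  $\tilde{c}(\delta(S))<2\tilde{\lambda}/k$.

  We compute the skeleton $H$, its frames, and the list $\cS$ for
  $\tilde{c}$. The cut defined by $S$ is in $\cS$. All weights in the
  instances below are computed from $c$. The output is the disjoint
  union, over all guesses of $\Lambda$, of instances of two kinds.
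  \begin{enumerate}
  \item Consider the $2^{k-2}$ cuts in $\cS$ that are cheapest under
    $\tilde{c}$. For each side $A$ of one of them with
    $|V \setminus A| \ge k-1$, construct by induction an instance for
    the $(k-1)$-cuts of $G-A$. Add a class with one node of weight
    $c(\delta(A))$, joined to all other nodes by edges of weight zero.
  \item For each frame apply Lemma~\ref{lem:encode} to the preorder of
    $T$, with $k'=k$ and $r=k-1$. The family $\cF_1$ contains the empty
    set and, for each cut $(A,V \setminus A)$ in $\cS$ with
    $|\delta_H(A)| \le 3\mu$, the set of gaps of the tree edges in
    $Z \cup \cl(\delta_H(A))$. Each of $\cF_2,\ldots,\cF_{k-1}$
    contains, for each bundle, the set of gaps of its tree edges.
  \end{enumerate}
  The bounds on time and size follow from the preceding lemmas, and
  every clique represents a $k$-cut at its capacity.

  Suppose first that $\tilde{c}(\delta(S))<\tilde{\lambda}/(k-1)$. By
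  Theorem~\ref{thm:ghll}, $S$ is one of the sets $A$ used for the first
  kind. The other parts of $\cP$ form a minimum $(k-1)$-cut of $G-S$,
  so some clique has weight $\lambda_k$.

  Otherwise $\tilde{c}(\delta(S)) \ge \tilde{\lambda}/(k-1)$. Put
  $J=E_H(\cP)$ and $Y=\delta_H(S) \subseteq J$. By (\ref{eq:skeleton})
  we have $|J| \le 2k\mu$, $|Y| \le 3\mu$, and
  $$\frac{|J \setminus Y|}{\mu}+\eps
  \le k-\frac{k}{k-1}+(10k+1)\eps
  = k-1-\frac{1}{k-1}+\frac{10k+1}{20k^2} < k-1.$$
  By Theorem~\ref{thm:frames}, in some frame $T \cap J$ has at most $h$
  edges and is covered by $Z \cup \cl(Y)$ and $k-2$ bundles. Every
  break of $\cP$ is a gap of an edge of $T \cap J$. By
  Lemma~\ref{lem:encode}, $\cP$ arises from a clique in an instance of
  the second kind.
\end{proof}

\subsection{Implications of the reduction}

The reduction in the other direction is known
\cite{DEFPR03,GLL18,Li19}. We include the short proof to show that the
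sizes match.

\begin{proposition}
  \label{prop:converse}
  Minimum weight $(k-1)$-clique on $N$ nodes reduces in $O(N^2)$ time
  to \kcut on $N+1$ vertices. Detecting a $(k-1)$-clique reduces in
  $O(N^2)$ time to \kcut in a simple graph on $O(N)$ vertices.
\end{proposition}
\begin{proof}
  After a shift, the edge weights $w_e$ lie between $0$ and some $U$.
  Give edge $e$ the capacity $k^2U+1-w_e$. If the graph has a
  $(k-1)$-clique, then the $(k-1)$-sets $A$ that maximize the capacity
  $c(E[A])$ inside $A$ are the cliques of minimum weight. Let $M$ be
  the largest capacitated degree and put $\Delta=kM+1$. Add a vertex
  $z$, joined to each old vertex so as to raise its degree to $\Delta$.
  Isolating the vertices of $A$ costs $(k-1)\Delta-c(E[A])$. Any other
  $k$-cut separates at least $k$ vertices from $z$, and so costs at
  least $k(\Delta-M)>(k-1)\Delta$.

  For detection we have $U=0$. Replace $z$ by a complete graph on
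  $k\Delta+1$ vertices, and join each old vertex to the required number
  of distinct vertices in it. Splitting this complete graph costs at
  least $k\Delta$, so no minimum $k$-cut splits it.
\end{proof}

By Theorem~\ref{thm:main} and Proposition~\ref{prop:converse}, for
every $k \ge 3$ and $\alpha \ge 2$, \kcut can be solved in
$n^{\alpha+o(1)}$ time if and only if minimum weight $(k-1)$-clique
can. This holds for deterministic and for randomized algorithms, and
also when both problems are restricted to polynomially bounded weights.

To obtain explicit bounds we quote three algorithms for the min-plus
product. For $N \times N$ matrices with polynomially bounded integer
entries it can be computed deterministically in $O(N^{2.9995})$ time
\cite{AV26}, and by an earlier randomized algorithm in
$N^3/2^{\Omega(\sqrt{\log N})}$ time \cite{Williams14}. For matrices of
any shape with entries in $\{0,\ldots,s,\infty\}$ it costs
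$\tilde{O}(s)$ times as much as an ordinary product \cite{AGM97}.

\begin{corollary}
  \label{cor:times}
  Fix $k \ge 4$. A minimum $k$-cut can be found
  \begin{enumerate}
  \item deterministically in $n^{k-1-\floor{(k-1)/3}/2000+o(1)}$ time,
    if the capacities are polynomially bounded;
  \item deterministically in $(1+\lambda_k)\,n^{\omega_{k-1}+o(1)}$
    time, which is at most $Un^{\omega_{k-1}+1+o(1)}$ if the capacities
    are at most $U$.
  \end{enumerate}
\end{corollary}
\begin{proof}
  Let $r=k-1$ and take the instance from Theorem~\ref{thm:main}. For
  the first bound, try all choices of nodes in $r \bmod 3$ of the
  classes, and divide the other classes into three equal groups. Each
  choice leaves a minimum weight triangle problem on
  $n^{\floor{r/3}+o(1)}$ nodes, which one min-plus product solves.

  For the second bound, try $s=1,2,4,\ldots$ in turn. Delete the edges
  of weight more than $s$, form groups of $r_1$, $r_2$ and $r_3$
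  classes, and find a minimum weight triangle in
  $s\,n^{\omega_r+o(1)}$ time. Stop when its weight is at most $s$. As
  the weights are non-negative, this happens exactly when
  $s \ge \lambda_k$, and the triangle is then optimal. Isolating $k-1$
  vertices shows that $\lambda_k \le kUn$.
\end{proof}

Only the first bound depends on \cite{AV26}. With \cite{Williams14} in
its place, the randomized reduction gives the running time
$n^{k-1}/2^{\Omega(\sqrt{\log n})}$.

\section{\kcut in simple graphs}
\label{sec:simple}
For simple unweighted graphs we now remove the factor $1+\lambda_k$
from Corollary~\ref{cor:times}. As before, write $k-1=r_1+r_2+r_3$ with
the terms as equal as possible.

\begin{theorem}
  \label{thm:simple}
  Fix $k \ge 4$. In a simple graph, \kcut reduces deterministically to
  finding triangles in $n^{o(1)}$ unweighted tripartite graphs with
  parts of sizes $n^{r_1+o(1)}$, $n^{r_2+o(1)}$ and $n^{r_3+o(1)}$. The
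  reduction takes time almost linear in the size of their adjacency
  matrices. In particular, a minimum $k$-cut can be found in
  $n^{\omega_{k-1}+o(1)}$ time.
\end{theorem}

Here the adjacency matrices are the three rectangular matrices between
the parts. The case $\lambda_k=0$ is trivial, so we assume
(\ref{eq:estimate}). Note that $\Lambda \le kn$.

The first step is a form of the decomposition of He and Li \cite{HL22},
which builds on \cite{KT19,Li19}. Apart from some isolated vertices, a
minimum $k$-cut survives in a contraction of $G$ to $\Oh(n/\Lambda)$
vertices. We derive the version that we need from
Lemma~\ref{lem:laminar}.

\begin{lemma}
  \label{lem:cores}
  Let $G$ be simple and let $\Lambda \ge 10k^2$. In $\Oh(n^2)$ time we
  can partition $V$ into $\Oh(n/\Lambda)$ \emph{cores} so that the
  following holds. Every minimum $k$-cut is obtained, for some
  $0 \le a \le k-1$, by isolating $a$ vertices in a $(k-a)$-cut $\cQ$
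  that splits no core. These vertices lie in cores of size more than
  $k$, and
  $$c(\cQ) \le \lambda_k
  -a\lambda_k\left(\frac{1}{k-1}-\frac{1}{2k^2}\right).$$
\end{lemma}
\begin{proof}
  Put $\gamma=\Lambda/(10k^2) \ge 1$. Process the sets $A \in \cL$ in
  order of increasing size. If at least $\gamma/q$ vertices of $A$ are
  not yet in a cluster, they form a new cluster, \emph{generated} by
  $A$. The vertices left at the end form one more cluster. There are at
  most $nq/\gamma$ generating sets, and every edge between two clusters
  leaves one of them. By Lemma~\ref{lem:laminar} there are $\Oh(n)$
  such edges.

  By laminarity, for every $A \in \cL$ and every cluster $K$, either
  $K \subseteq A$ or $|K \cap A|<\gamma/q$. Let $\cP$ be a minimum
  $k$-cut, and apply this to the at most $q$ sets that
  Lemma~\ref{lem:laminar} provides for $\cP$. It follows that all but
  at most $\gamma$ vertices of $K$ lie in a single part of $\cP$. We
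  fix such a part and call it the \emph{home} of the vertices of $K$.

  Call a vertex \emph{loose} if it has more than $\gamma$ neighbors
  outside its cluster or its degree is less than $\Lambda/(k-1)$. There
  are $\Oh(n/\Lambda)$ vertices of the first type. There are at most
  $k-2$ of the second type, since $\lambda_k \ge \Lambda$. If a cluster
  has at most $k$ vertices that are not loose, we declare them loose as
  well. Each loose vertex is a core by itself, and the remaining
  vertices of each cluster form a core. The number of cores is
  $\Oh(n/\Lambda)$.

  Let $I$ be the set of vertices that are not loose and lie outside
  their home, and let $u \in I$. Because $G$ is simple, all but at most
  $2\gamma$ edges at $u$ lead to its home. Also
  $\deg(u) \ge \Lambda/(k-1)>4\gamma$. Moving $u$ to its home therefore
  decreases the capacity, and the minimality of $\cP$ forces $\{u\}$ to
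  be a part of $\cP$. The home of $u$ has more than $2\gamma$ vertices,
  so it is not a singleton and is disjoint from $I$. Hence
  $a=|I| \le k-1$. Moving all vertices of $I$ to their homes gives a
  $(k-a)$-cut $\cQ$ that splits no core. Each of them saves at least
  $\Lambda/(k-1)-2\gamma$ edges, and no edge is counted twice. By
  (\ref{eq:estimate}) this saving is at least
  $\lambda_k(1/(k-1)-1/(2k^2))$.
\end{proof}

Call a class of an instance \emph{short} if it has $\Oh(n/\Lambda)$
nodes. We may attach an integer of magnitude $O(\Lambda)$ to each node
of a short class and still have only $\Oh(n)$ nodes. This lets us
eliminate the weights.

\begin{lemma}
  \label{lem:unweight}
  Consider a $(k-1)$-instance whose weights have magnitude
  $O(\Lambda)$. Suppose that $b$ of its classes are short, that the
  other classes have at most $n$ nodes each, and that the edges among
  these other classes have weights in $\{-1,0\}$. Then finding a
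  minimum weight clique reduces to $n^{o(1)}$ unweighted triangle
  problems of the sizes stated in Theorem~\ref{thm:simple}.
\end{lemma}
\begin{proof}
  Form groups of $r_1$, $r_2$ and $r_3$ classes. Put one of the $b$
  short classes in the first group if $b \ge 1$, and another in the
  second group if $b \ge 2$. We obtain a tripartite graph with node
  weights and with edge weights $w_{12},w_{13},w_{23}$. By binary
  search it suffices to find a triangle $xyz$ of weight at most a given
  number $s$.

  Suppose $b \ge 1$. Move the node weights into $w_{12}$ and $w_{13}$.
  Replace each $x$ by the pairs $(x,\alpha)$, where $\alpha$ runs over
  the $O(\Lambda)$ possible values of $w_{13}$. Replace each $y$ by the
  pairs $(y,\alpha')$, where $\alpha'$ runs over the possible values of
  $w_{23}$. There are $O(1)$ of these if $b=1$ and $O(\Lambda)$ if
  $b \ge 2$, so the parts have the required sizes. Among pairs that
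  were adjacent, join $(x,\alpha)$ to $z$ if $w_{13}(x,z)=\alpha$, join
  $(y,\alpha')$ to $z$ if $w_{23}(y,z)=\alpha'$, and join $(x,\alpha)$
  to $(y,\alpha')$ if $w_{12}(x,y)+\alpha+\alpha' \le s$. The triangles
  of this graph correspond to the triangles of weight at most $s$.

  Suppose $b=0$. The three edge weights take $O(1)$ values and we guess
  them. Only node weights remain, and we remove them by the known
  reductions of \cite{VW09,ALW14}, which we recall. After a shift the
  condition reads $w_x+w_y+w_z \le s$ with non-negative integers. Let
  $$D_j=\floor{s/2^j}-\floor{w_x/2^j}-\floor{w_y/2^j}-\floor{w_z/2^j}.$$
  The condition is $D_0 \ge 0$, and it holds if $D_j \ge 3$ for some
  $j$. Moreover $D_j \le 2D_{j+1}+1$, and $D_j=0$ for large $j$. So it
  holds if and only if $D_0 \in \{0,1,2\}$ or some $D_j \in \{3,4,5\}$.
  This leaves $O(\log n)$ equations to test.

  Write the numbers in one such equation in base
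  $2^{\lceil\sqrt{\log n}\rceil}$ and guess the $O(\sqrt{\log n})$
  carries. The equation becomes $v_x+v_y+v_z=0$, for integer vectors of
  squared norm $n^{o(1)}$ attached to the nodes. Guess the three
  squared norms and keep only the nodes that have them. Keep the edge
  $xy$ only if $\|v_x+v_y\|^2$ equals the guess for $\|v_z\|^2$, and
  likewise for $xz$ and $yz$. A triangle that satisfies the equation
  survives under the correct guesses. Conversely, every surviving
  triangle has
  $$\|v_x+v_y+v_z\|^2=\|v_x+v_y\|^2+\|v_x+v_z\|^2+\|v_y+v_z\|^2
  -\|v_x\|^2-\|v_y\|^2-\|v_z\|^2=0.$$
  The total number of guesses is $n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
  If $\Lambda<10k^2$, take the instance of Theorem~\ref{thm:main} and
  delete the edges of weight more than $2\Lambda$. All classes are
  short, so Lemma~\ref{lem:unweight} applies. Otherwise let $G'$ be the
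  capacitated graph obtained by contracting the cores of
  Lemma~\ref{lem:cores}. Fix a minimum $k$-cut, with $a$ and $\cQ$ as
  in that lemma. The algorithm tries every value of $a$.

  If $a=0$ then the cut survives in $G'$. We apply
  Theorem~\ref{thm:main} to $G'$ and delete the edges of weight more
  than $2\Lambda$. Again all classes are short.

  Let $a \ge 1$ and put $b=k-1-a$. Take the skeleton $H$ of $G$ and
  contract the cores in it. The result is rich, and each of its frames
  has $\Oh(n/\Lambda)$ bundles. The partition $\cQ$ is relevant. By
  (\ref{eq:skeleton}) and Lemma~\ref{lem:cores}, the set $J=E_H(\cQ)$
  satisfies
  $$\frac{|J|}{\mu}+\eps
  \le k-a\left(\frac{k}{k-1}-\frac{1}{2k}\right)+(5k+1)\eps
  < k-a-\frac{1}{2k}+\frac{5k+1}{20k^2} < k-a.$$
  By Theorem~\ref{thm:frames} with $Y=\emptyset$, in some frame
  $T \cap J$ has at most $h$ edges and is covered by $Z$ and $b$
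  bundles. For each frame we apply Lemma~\ref{lem:encode} to $G'$ with
  $k'=k-a$ and $r=b+1$. The first family has a single member, the set
  of gaps of the tree edges in $Z$. The other $b$ families are formed
  from the bundles. The first class then has $\Oh(1)$ nodes, the other
  classes are short, and $\cQ$ arises from a clique.

  We extend each of these instances by $a$ classes that choose the
  isolated vertices. For each new class we guess the label that its
  vertex has before it is isolated. The nodes of a new class are the
  vertices $u$ of $G$ that lie in cores of size more than $k$, and they
  have weight zero. A node $u$ with guessed label $\psi$ is joined to
  an old node unless the territory of that node gives $u$ a label other
  than $\psi$. The weight of this edge is the number of neighbors of
  $u$ that have label $\psi$ in that territory. Two nodes of different
  new classes are joined if they are distinct vertices. The weight is
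  $-1$ if they are adjacent in $G$ and have the same guessed label, and
  $0$ otherwise. All these weights can be read off from prefix sums.

  A clique now specifies a $(k-a)$-cut and $a$ distinct vertices.
  Isolating these vertices empties no core, so it produces a $k$-cut.
  The additional edges cut are those from an isolated vertex to its
  former part. Such an edge is counted twice if both of its ends are
  isolated, and the weight $-1$ corrects this. So the weight of the
  clique is the capacity of the $k$-cut, and our minimum $k$-cut is
  represented.

  Finally we try each of the $\Oh(1)$ nodes of the first class. We
  record its weight, delete its non-neighbors, and add the weights of
  its edges to their other ends. This leaves a $(k-1)$-instance. The
  negative weights in a clique sum to more than $-k^2$, so we may
  delete all nodes and edges of weight more than $2\Lambda+k^2$.
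  Lemma~\ref{lem:unweight} now applies. Each of the resulting triangle
  problems is solved by one matrix product in $n^{\omega_{k-1}+o(1)}$
  time.
\end{proof}

\paragraph{Tightness and remaining questions:} By
Proposition~\ref{prop:converse}, an exponent below $\omega_{k-1}$ for
simple graphs would improve on the algorithms of \cite{NP85,EG04} for
clique detection. For $k=4$, Theorem~\ref{thm:simple} is a reduction to
triangles on $n^{1+o(1)}$ nodes, so the two problems have the same
exponent. For $k \ge 5$ we match the matrix multiplication bound, but
we do not have a reduction from simple graphs to unweighted
$(k-1)$-clique detection itself. We have also made no attempt to
control the dependence on $k$. The exponent of $\log n$ in the
randomized reduction grows with $C_1$, and it would be interesting to
replace it by an absolute constant.

\end{document}
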